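\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Qab}{\Q^{\rm ab}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\fr}[1]{\left\{ #1 \right\}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}

\title[Noncyclotomic eigenvalues of association schemes]{Noncyclotomic eigenvalues and Schur indices of association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct symmetric association schemes with an eigenvalue of any prescribed degree over the maximal cyclotomic extension of $\Q$. This disproves the cyclotomic eigenvalue conjecture, which originates in a question of Norton recorded in \cite{BI}. We also show that the Benard-Schacher Theorem fails for association schemes, and we characterize the metabelian number fields that are contained in the field of values of a character of a scheme.
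\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Let $X$ be a finite set. An {\em association scheme} on $X$ is a partition of $X\times X$ into relations whose adjacency matrices include the identity, are permuted by transposition, and span an algebra. This algebra, taken over $\C$ or over $\Q$, is the {\em adjacency algebra}. The scheme is {\em commutative} if its adjacency algebra is commutative, and {\em symmetric} if all the adjacency matrices are symmetric. Its {\em classes} are the relations other than the identity, and its {\em eigenvalues} are those of the adjacency matrices. The {\em field of values} of a character of the complex adjacency algebra is generated by its values on the adjacency matrices. For an irreducible character, this field is the center of the corresponding simple component of the rational adjacency algebra, and the index of that component is the {\em Schur index} of the character.

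The orbits on $X\times X$ of a transitive permutation group form a scheme. In this case the simple components of the rational adjacency algebra are Brauer equivalent to simple components of a rational group algebra. Therefore the character values lie in the maximal cyclotomic extension $\Qab$ of $\Q$. Moreover, the Benard-Schacher Theorem \cite{BS} applies: a character of Schur index $n$ has a primitive $n$-th root of unity in its field of values.

The aim of this paper is to show that neither property holds for schemes in general. In 1980 Norton asked whether the eigenvalues of every commutative scheme lie in $\Qab$ (see \cite{BI} and \cite{HM}). The affirmative answer is known as the {\em cyclotomic eigenvalue conjecture}. Munemasa \cite{Mun} proved it for schemes with rational Krein parameters. Herman and Maleki \cite{HM} proved it for commutative schemes with four relations and for nonsymmetric ones with five. They also found feasible parameter sets with five relations and noncyclotomic eigenvalues, but not schemes realizing them. We know of no earlier counterexample. Schur indices of schemes were studied in \cite{HR}.

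Our main result (Theorem~\ref{main}) gives, for every $n\ge 2$, a symmetric scheme with an eigenvalue of degree $n$ over $\Qab$. For $n=3$ there is one with $168$ points and $7$ classes, which has the roots of $x^3-24x+16$ among its eigenvalues. The theorem also gives characters of arbitrarily large Schur index whose field of values is abelian and contains no root of unity other than $\pm1$. Finally, it shows that a Galois number field with metabelian group lies in the field of values of an irreducible character of some scheme exactly when complex conjugation is central in that group. The schemes in the last two statements are not claimed to be commutative. All our schemes are imprimitive, so the conjecture is not decided here for primitive schemes.

Our approach resembles the treatment of cyclotomic algebras by Herman, Olteanu and del R\'{\i}o \cite{HOR}, which builds on \cite{AS}. There a factor set of an abelian group is replaced by a short list of data, one decides which data can be realized, and the local indices are read from the data. In \cite{HOR} the data are roots of unity. In Section~\ref{SecFS} we realize factor sets of a cyclic group inside adjacency algebras, with a datum $\gamma$ that is a product of Gauss sums. In Section~\ref{SecEig} we read the eigenvalues and local indices from the prime factorization of $\gamma$. The schemes are obtained by merging the relations of a coherent configuration under a group of algebraic automorphisms, which is a standard device (see e.g. \cite{KMPWZ}).

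We use the following facts on Gauss sums \cite[Chapter 6]{Was}. Let $q=p^r$ with $p$ prime, and let $\psi(x)=\exp(2\pi i\,{\rm Tr}(x)/p)$ for $x\in\F_q$. All the characters $\chi$ of $\F_q^\times$ that we consider satisfy $\chi(-1)=1$. We set $\chi(0)=0$, even if $\chi=1$. For $\chi\ne1$ let
$$G(\chi)=\sum_{x\in\F_q}\chi(x)\psi(x),\qquad g(\chi)=G(\chi)/\sqrt q,$$
and let $g(1)=1$. Then
\begin{equation}\label{gauss}
g(\chi^{-1})=\overline{g(\chi)}=g(\chi)^{-1}\quad\text{and}\quad g(\chi^p)=g(\chi).
\end{equation}
If $\chi$, $\chi'$ and $\chi\chi'$ are nontrivial, then $G(\chi)G(\chi')/G(\chi\chi')$ is the Jacobi sum $J(\chi,\chi')=\sum_x\chi(x)\chi'(1-x)$. For $\tau\in\Gal(\Qab/\Q)$, the quotient $\tau(g(\chi))/g(\tau\circ\chi)$ is a root of unity. Fix a valuation $v_p$ of $\overline\Q$ with $v_p(p)=1$, and let $\omega$ be the corresponding Teichm\"uller character of $\F_q^\times$. Writing $\fr{x}$ for the fractional part of $x$, Stickelberger's Theorem states that
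\begin{equation}\label{stick}
v_p(G(\omega^{-j}))=\sum_{l=0}^{r-1}\fr{\frac{p^lj}{q-1}}\qquad(j\not\equiv0\bmod q-1).
\end{equation}

\section{Factor set calculations}\label{SecFS}

We write $\Z_m$ for $\Z/m\Z$ and $\zeta_m$ for a primitive $m$-th root of unity. The following notation is fixed in this section.

\begin{notation}\label{Not}
Let $m\ge2$ and $N\ge3$ be integers, $q$ a prime power, and $\log:\F_q^\times\to\Z_m$ a surjective homomorphism with $\log(-1)=0$. Let $f=(f_i)_{i\in I}$ be a finite nonempty family of maps $f_i:\Z_N\to\Z_m$, and set
$$e_i(a,b)=f_i(b)-f_i(a).$$
For a character $\lambda$ of $\Z_m$ we write $\chi=\lambda\circ\log$ and define
$$g_\lambda(a,b)=\prod_{i\in I}g(\chi^{e_i(a,b)}),\qquad
\alpha_\lambda(a,b,c)=\frac{g_\lambda(a,b)\,g_\lambda(b,c)}{g_\lambda(a,c)}.$$
For $S\subseteq I$, let $Z(a,b,S)$ be the subgroup of $\Z_m$ generated by the $e_i(a,b)$ with $i\notin S$.
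\end{notation}

Let $X=\Z_m\times\F_q^I\times\Z_N$. The {\em type} of a pair of points $(s,x,a)$, $(s',y,b)$ of $X$ is the list $(a,b,S,h)$, where $S=\{i:x_i\ne y_i\}$ and
$$h=s'-s+\sum_{i\in S}e_i(a,b)\log(y_i-x_i)\ \in\ \Z_m/Z(a,b,S).$$
Every such list occurs as a type. Let $R(a,b,S,h)$ be the adjacency matrix of the set of pairs of that type. Since $\log(-1)=0$, its transpose is $R(b,a,S,-h)$. We denote by $\A$ and $\A_\Q$ the complex and the rational span of these matrices.

We first find a basis of $\A$ that displays its multiplication. Consider the matrices
$$L_\lambda=\left(\lambda(s'-s)/m\right)_{s,s'\in\Z_m},\quad K(\chi)=\left(\chi(y-x)\right)_{x,y\in\F_q},\quad P=(1/q)_{x,y\in\F_q},$$
and let $\epsilon_{ab}$ be the matrix units indexed by $\Z_N$. Set $M(\chi)=K(\chi)/\sqrt q$ if $\chi\ne1$, and $M(1)=\Id-P$. We call $(\lambda,U,a,b)$ {\em allowed} if $U\subseteq I$ and $\lambda$ is trivial on $Z(a,b,U)$. For an allowed list we define
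$$w(\lambda,U,a,b)=L_\lambda\otimes\bigotimes_{i\in U}M(\chi^{e_i(a,b)})\otimes\bigotimes_{i\notin U}P\otimes\epsilon_{ab},$$
where the factor with index $i$ acts on the $i$-th coordinate of $\F_q^I$.

\begin{lemma}\label{basis}
The matrices $w(\lambda,U,a,b)$ form a basis of $\A$. They satisfy
\begin{equation}\label{mult}
w(\lambda,U,a,b)\,w(\lambda,U,b,c)=\alpha_\lambda(a,b,c)\,w(\lambda,U,a,c),
\end{equation}
and all other products of two of them are zero. In particular, $\A$ is an algebra.
\end{lemma}

\begin{proof}
By Fourier inversion on the groups $\Z_m/Z(a,b,U)$, the space $\A$ has a basis indexed by the allowed lists and formed by the matrices
\begin{align*}
W(\lambda,U,a,b)&=\sum_h\lambda(h)R(a,b,U,h)\\
&=mL_\lambda\otimes\bigotimes_{i\in U}K(\chi^{e_i(a,b)})\otimes\bigotimes_{i\notin U}\Id\otimes\epsilon_{ab}.
\end{align*}
Fix $\lambda$, $a$ and $b$, and write $e=e_i(a,b)$. If $\lambda(e)\ne1$, then $i$ belongs to every allowed $U$. Otherwise $\chi^e=1$ and there is no condition on $i$. In these two cases we have, respectively,
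\begin{equation}\label{change}
K(\chi^e)=\sqrt q\,M(\chi^e)\qquad\text{and}\qquad
\begin{cases}K(1)=-M(1)+(q-1)P,\\ \Id=M(1)+P.\end{cases}
\end{equation}
These substitutions are invertible, so the $w$'s also form a basis.

For every $\chi$, the matrix $M(\chi)$ annihilates the constant functions. It multiplies the function $x\mapsto\psi(\xi x)$, for $\xi\ne0$, by $g(\chi)\chi(\xi)^{-1}$. Hence $M(\chi)P=PM(\chi)=0$ and
$$M(\chi)M(\chi')=\frac{g(\chi)g(\chi')}{g(\chi\chi')}\,M(\chi\chi').$$
The $L_\lambda$ are orthogonal idempotents and $P^2=P$. The multiplication rules follow, because the indices $i\notin U$ contribute the factor $1$ to $\alpha_\lambda(a,b,c)$ in (\ref{mult}).
\end{proof}

Thus $\A$ is the direct sum of the ideals $\A(\lambda,U)$ spanned by the $w(\lambda,U,a,b)$ with $\lambda$ and $U$ fixed. We say that $(d,t,\pi)\in\Z_N\times\Z_m^\times\times{\rm Sym}(I)$ is {\em admissible} if the following conditions hold for all $i$, $a$, $b$, $c$ and $\lambda$:
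\begin{itemize}
\item[(C1)] $e_{\pi(i)}(a+d,b+d)$ and $e_i(a,b)$ generate the same subgroup of $\Z_m$.
\item[(C2)] $\alpha_{\lambda^t}(a+d,b+d,c+d)=\alpha_\lambda(a,b,c)$.
\end{itemize}
The admissible triples form a group. By (C1), this group acts linearly on $\A$ and on $\A_\Q$ by the rule
$$R(a,b,S,h)\mapsto R(a+d,b+d,\pi(S),t^{-1}h).$$

\begin{proposition}\label{scheme}
An admissible triple $(d,t,\pi)$ acts on $\A$ as an algebra automorphism, which maps $w(\lambda,U,a,b)$ to $w(\lambda^t,\pi(U),a+d,b+d)$. If $H$ is a group of admissible triples that projects onto $\Z_N$, then the sums of the $H$-orbits of the $R(a,b,S,h)$ are the adjacency matrices of an association scheme $\X(f,H)$ on $X$. Its adjacency algebra is the fixed algebra $\A^H$.
\end{proposition}

\begin{proof}
The triple maps $W(\lambda,U,a,b)$ to $W(\lambda^t,\pi(U),a+d,b+d)$. By (C1), we have $\lambda(e_i(a,b))=1$ if and only if $\lambda^t(e_{\pi(i)}(a+d,b+d))=1$. The coefficients in (\ref{change}) depend only on whether this condition holds. Therefore the $w$'s are permuted in the same way as the $W$'s. By (\ref{mult}) and (C2), the action preserves products.

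The orbit sums are $0$-$1$ matrices whose supports partition $X\times X$, and they span the subalgebra $\A^H$. They are permuted by transposition, since transposition commutes with $H$. Finally, the orbit sum of $R(0,0,\emptyset,0)$ is $\sum_aR(a,a,\emptyset,0)$, which is the identity.
\end{proof}

Suppose that a triple $(1,t,\pi)$ is admissible. Then $k(a,b)=|\{i:e_i(a,b)\ne0\}|$ satisfies $k(a+1,b+1)=k(a,b)$. We set $k=k(0,1)$, fix a faithful character $\lambda$ of $\Z_m$, and define
$$\gamma=q^{Nk/2}\prod_{a\in\Z_N}g_\lambda(a,a+1)\qquad\text{and}\qquad T=\sum_{a\in\Z_N}R(a,a+1,I,0).$$
The matrix $T$ is an adjacency matrix of $\X(f,H)$ for every $H$ as in Proposition~\ref{scheme}. The next result shows that $\gamma$ is the datum that describes the relevant part of the adjacency algebra.

\begin{proposition}\label{data}
Let $H$ be generated by an admissible triple $(1,t,\pi)$ with $t^N=1$ and $\pi^N=1$.
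\begin{enumerate}
\item If $t=1$ and $\theta^N=\gamma$, then $\A^H$ has a linear character whose value on $T$ is $(-1)^{|I|-k}\theta$.
\item If $t=1$, $\pi=1$, $m$ is prime and every $f_i$ is injective, then $\X(f,H)$ is commutative and every $N$-th root of $\gamma$ is an eigenvalue of $T$.
\item Suppose that $t$ has order $N$. Let $E=\Q(\zeta_m)$, let $\sigma\in\Gal(E/\Q)$ be given by $\sigma(\zeta_m^t)=\zeta_m$, and let $F$ be the fixed field of $\sigma$. Then $\gamma\in F$, and the cyclic algebra $(E/F,\sigma,\gamma)$ is a simple component of the rational adjacency algebra of $\X(f,H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a faithful character $\mu$ of $\Z_m$, put $u^\mu_{ab}=q^{k(a,b)/2}w(\mu,I,a,b)$. By Fourier inversion and (\ref{change}), the component of $R(a,b,S,h)$ in $\A(\mu,I)$ is zero if $Z(a,b,S)\ne0$. Otherwise it is
\begin{equation}\label{comp}
(-1)^{|\{i\in S\,:\,e_i(a,b)=0\}|}\,\mu(h)^{-1}u^\mu_{ab}.
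\end{equation}
Write $u_{ab}=u^\lambda_{ab}$ and $u=\sum_au_{a,a+1}$. By (\ref{mult}), the elements $w(\lambda,I,a,b)/g_\lambda(a,b)$ multiply as matrix units. Hence $u^N=\gamma\sum_au_{aa}$, where $\sum_au_{aa}$ is the identity of $\A(\lambda,I)$. Moreover, $u^j$ is a linear combination of the $u_{a,a+j}$ with nonzero coefficients.

(1). The ideal $\A(\lambda,I)$ is $H$-invariant. Its fixed algebra has dimension $N$ and contains $u$, so it is $\C[u]\simeq\C[x]/(x^N-\gamma)$. This is a direct factor of $\A^H$, and by (\ref{comp}) the component of $T$ in it is $(-1)^{|I|-k}u$.

(2). Every ideal $\A(\mu,U)$ is now $H$-invariant. If $\mu=1$, then the $w(1,U,a,b)$ are matrix units, and the fixed algebra is the algebra of circulant matrices. If $\mu\ne1$ and $U\ne I$, then only lists with $a=b$ are allowed, and the fixed algebra has dimension $1$. If $\mu\ne1$ and $U=I$, then $\mu$ is faithful and the fixed algebra is commutative by the proof of (1). Hence $\A^H$ is commutative. The assertion on $T$ follows from (1), since $k=|I|$.

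(3). Let $\varepsilon$ be the sum of the identities of the $\A(\mu,I)$, for $\mu$ faithful. This is a rational matrix, so it is a central idempotent of $\A_\Q$, and it is fixed by $H$. By (\ref{comp}), the algebra $\varepsilon\A_\Q$ consists of the elements
$$\sum_{a,b}\ \sum_{\tau\in\Gal(E/\Q)}\tau(z_{ab})\,u^{\tau\circ\lambda}_{ab}\qquad(z_{ab}\in E).$$
Projection to $\A(\lambda,I)$ identifies it with $\bigoplus_{a,b}Eu_{ab}$. By Proposition~\ref{scheme}, the generator of $H$ then acts by $zu_{ab}\mapsto\sigma(z)u_{a+1,b+1}$.

The fixed ring contains $u$ and the elements $\iota(z)=\sum_a\sigma^a(z)u_{aa}$, for $z\in E$. A fixed element of $\bigoplus_aEu_{a,a+j}$ is determined by its coefficient at $u_{0j}$. Hence the fixed ring is $\bigoplus_{j=0}^{N-1}\iota(E)u^j$. Since $u^N$ is fixed, we have $\gamma\in F$ and $u^N=\iota(\gamma)$. As $u\,\iota(z)=\iota(\sigma(z))u$, the fixed ring is the stated cyclic algebra.
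\end{proof}

It remains to find families $f$ that satisfy (C2). By (\ref{gauss}),
$$\alpha_\lambda(a,b,c)=g_\lambda(a,b)\,g_\lambda(b,c)\,g_\lambda(c,a).$$
This is invariant under cyclic permutations of $(a,b,c)$, and it equals $1$ if two of the arguments coincide. Consequently, {\em if $N=3$ and $t=1$, then {\rm (C2)} holds for every $f$ and $d$}. For larger $N$ we use the following realization result, in which $\Z_N$ is identified with $\{0,\dots,N-1\}$.

\begin{proposition}\label{realize}
In each of the following cases there are a family $f$ and a permutation $\pi$, with $\pi^N=1$, such that {\rm (C1)} holds for $d=1$ and $g_\lambda(a,b)=z_\lambda^{\sgn(b-a)}$ for all $\lambda$, $a$ and $b$.
\begin{enumerate}
\item $m$ is a prime with $m\ge N+2$, and $z_\lambda=g(\chi)g(\chi^3)/g(\chi^2)^2$. In this case one can take $\pi=1$ and all the $f_i$ injective.
\item $m$ is arbitrary, $x,y\in\Z_m$, and $z_\lambda=\left(g(\chi^{x+y})/g(\chi^x)g(\chi^y)\right)^2$.
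\end{enumerate}
In both cases, $(1,t,\pi)$ is admissible provided that $z_{\lambda^t}=z_\lambda$ for every $\lambda$, and then $\gamma=q^{Nk/2}z_\lambda^{N-2}$.
\end{proposition}

\begin{proof}
Fix $a_0<b_0$, a map $\phi:\Z_N\to\Z_m$, and $x,y\in\Z_m$. For $j,l\in\{0,1\}$, let $\phi_{jl}$ be obtained from $\phi$ by subtracting $jx$ from its value at $a_0$ and adding $ly$ to its value at $b_0$. Consider the four maps
\begin{equation}\label{four}
\phi_{00},\quad\phi_{11},\quad-\phi_{10},\quad-\phi_{01}.
\end{equation}
If $\{a,b\}\ne\{a_0,b_0\}$, then $\phi_{jl}(b)-\phi_{jl}(a)$ is independent of $j$ or independent of $l$. So the contributions of the four maps to $g_\lambda(a,b)$ cancel, by (\ref{gauss}). With $e=\phi(b_0)-\phi(a_0)$, their contribution to $g_\lambda(a_0,b_0)$ is
$$\frac{g(\chi^e)\,g(\chi^{e+x+y})}{g(\chi^{e+x})\,g(\chi^{e+y})},$$
and their contribution to $g_\lambda(b_0,a_0)$ is the inverse of this.

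In case (1), take $x=y=1$. Choose $\phi$ with $\phi(a_0)=0$ and $\phi(b_0)=1$, mapping the other elements of $\Z_N$ bijectively onto $\{3,\dots,N\}$. The maps (\ref{four}) are injective because $m\ge N+2$. Let $f$ consist of these four maps for every pair $a_0<b_0$. Then $g_\lambda$ is as required, and (C1) holds with $\pi=1$ because $m$ is prime.

In case (2), take $\phi=0$, and let $(\phi_i)_{i\in I_0}$ consist of the maps (\ref{four}) for every pair $a_0<b_0$. Set $I=I_0\times\Z_N\times\{\pm1\}$ and
$$f_{(i,j,\delta)}(a)=\begin{cases}\phi_i(a),&\text{if }j=0,\\ \delta\,\phi_i(a-j),&\text{if }j\ne0.\end{cases}$$
The contributions with $j\ne0$ cancel in pairs, and those with $j=0$ occur twice. So $g_\lambda$ is again as required. Condition (C1) holds for $\pi(i,j,\delta)=(i,j+1,\delta)$, because the two elements that it compares are equal up to sign.

In both cases $\alpha_\lambda(a,b,c)=z_\lambda^{o(a,b,c)}$, where
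$$o(a,b,c)=\sgn(b-a)+\sgn(c-b)+\sgn(a-c).$$
This exponent is $0$ if two arguments coincide, $1$ if $a,b,c$ are in increasing cyclic order, and $-1$ otherwise. Hence it is invariant under translation in $\Z_N$, which gives (C2). Finally, $\prod_ag_\lambda(a,a+1)=z_\lambda^{N-1}z_\lambda^{-1}$.
\end{proof}

\section{Eigenvalue and local index computations}\label{SecEig}

The symmetric matrices in the adjacency algebra of a commutative scheme form a subalgebra. Therefore, merging each relation with its transpose gives a symmetric scheme, the {\em symmetrization}. Suppose that $\X(f,H)$ is commutative. Then $T$ is a normal matrix, and $T\ne T^{\mathsf T}$ because $N\ge3$. So $T+T^{\mathsf T}$ is an adjacency matrix of the symmetrization, and $\theta+\overline\theta$ is one of its eigenvalues whenever $\theta$ is an eigenvalue of $T$.

We begin with a small case, which does not need Proposition~\ref{realize}.

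\begin{proposition}\label{small}
There is a symmetric scheme with $168$ points and $7$ classes that has the roots of $x^3-24x+16$ among its eigenvalues. These roots do not lie in $\Qab$. There is also a scheme with $168$ points that has a character of Schur index $3$ with field of values $\Q(\sqrt{-7})$.
\end{proposition}

\begin{proof}
Take $N=3$, $m=7$ and $q=8$, and let $f$ consist of one map, with values $0,1,2$ at $0,1,2$. Thus $X=\Z_7\times\F_8\times\Z_3$, and $T$ joins $(s,x,a)$ to $(s',y,a+1)$ when
$$x\ne y\quad\text{and}\quad s'-s+e_a\log(y-x)=0,\qquad\text{where }(e_0,e_1,e_2)=(1,1,-2).$$
Since $N=3$ and $g(\chi^2)=g(\chi)$, the nine triples $(d,t,1)$ with $t\in\{1,2,4\}$ are admissible. We have $\gamma=G(\chi)^2G(\chi^{-2})=8G(\chi)$. The nonzero elements of $\F_8$ of trace zero are $\beta,\beta^2,\beta^4$, where $\beta^3+\beta+1=0$. Hence
$$G(\chi)=2\left(\chi(\beta)+\chi(\beta)^2+\chi(\beta)^4\right)=-1\pm\sqrt{-7}.$$

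Let $H$ be the group of all nine triples. The adjacency algebra of $\X(f,H)$ is contained in that of the scheme defined by $(1,1,1)$. So Proposition~\ref{data}(2) shows that $\X(f,H)$ is commutative, and that every cube root $\theta$ of $\gamma$ is an eigenvalue of $T$. From $\theta\overline\theta=8$ and $\gamma+\overline\gamma=-16$ we see that the three numbers $\theta+\overline\theta$ are the roots of $x^3-24x+16$. The substitution $x=2y$ gives $y^3-6y+2$. This is an Eisenstein polynomial whose discriminant $756$ is not a square, so its Galois group is $S_3$.

In the symmetrization there are four relations with $a=b$, according to whether $x=y$ and whether $h=0$. There are also four with $a\ne b$. One has $x=y$. The others have $x\ne y$ and $h$ in $\{0\}$, $\{1,2,4\}$ or $\{3,5,6\}$, where $h$ is computed in the direction from $a$ to $a+1$. So there are $7$ classes.

Now let $H$ be generated by $(1,2,1)$. Proposition~\ref{data}(3) gives the simple component $(\Q(\zeta_7)/\Q(\sqrt{-7}),\sigma,\gamma)$, of degree $3$. The two primes of $\Q(\sqrt{-7})$ over $2$ are inert in $\Q(\zeta_7)$, and $\gamma$ has valuations $4$ and $5$ at them. Hence $\gamma$ is not a local norm at these primes, and the index is $3$.
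\end{proof}

For the general case we need two lemmas of number theory.

\begin{lemma}\label{kummer}
Let $\ell$, $m$ and $p$ be distinct primes and let $0\ne z\in\Q(\zeta_m)$. If $z$ is an $\ell$-th power in $\Qab$, then $v_p(\tau(z))\equiv v_p(z)\bmod\ell$ for every $\tau\in\Gal(\Q(\zeta_m)/\Q)$.
\end{lemma}

\begin{proof}
Let $z=y^\ell$ with $y\in\Qab$, and extend $\tau$ to an automorphism of $\Qab$ that fixes $\zeta_\ell$. An element of $\Gal(\Qab/\Q(\zeta_{m\ell}))$ multiplies $y$ by a power of $\zeta_\ell$. As it commutes with $\tau$, it multiplies $\tau(y)$ by the same power. Hence $\tau(y)/y\in\Q(\zeta_{m\ell})$. Since $p$ is unramified in this field, $v_p(\tau(y)/y)$ is an integer.
\end{proof}

The second lemma is a form of the classical fact that the Stickelberger ideal has finite index in the minus part of the group ring. We include a proof.

\begin{lemma}\label{span}
Let $u\in\Qab$ satisfy $u\overline u=1$. Then some positive power of $u$ is a product of integral powers of numbers $g(\chi)$, for characters $\chi$ of various finite fields with $\chi(-1)=1$.
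\end{lemma}

\begin{proof}
For a prime $p$, consider the function $\tau\mapsto v_p(\tau(u))$ on $\Gal(\Qab/\Q)$. It is zero for almost all $p$. It is locally constant, is invariant under the decomposition group of $p$, and changes sign under complex conjugation. So it is an odd function on $\Z_D^\times/\langle p\rangle$ for some $D$ prime to $p$. It is therefore a linear combination of odd Dirichlet characters $\eta$, of conductor prime to $p$, with $\eta(p)=1$.

Let $\eta$ be such a character and let $D_0$ be its conductor. Choose an even $r$ with $p^{r/2}\equiv1\bmod D_0$. Put $q=p^r$ and $\chi_j=\omega^{-j(q-1)/D_0}$ for $j\in\Z_{D_0}^\times$. Then $\chi_j(-1)=1$. If $\tau(\zeta_{D_0})=\zeta_{D_0}^{\,c}$, then (\ref{stick}) gives
$$\sum_j\overline\eta(j)\,v_p(\tau(g(\chi_j)))=\sum_j\overline\eta(j)\sum_{l=0}^{r-1}\left(\fr{\frac{p^ljc}{D_0}}-\frac12\right)=r\,B_{1,\overline\eta}\;\eta(c).$$
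The generalized Bernoulli number $B_{1,\overline\eta}$ is nonzero because $\eta$ is odd and primitive \cite[Chapter 4]{Was}. Thus the function attached to $u$ and $p$ is a complex linear combination of the functions attached to numbers $g(\chi)$ of characteristic $p$. All these functions take rational values, so it is also a rational linear combination of them.

The $g(\chi)$ of characteristic $p$ are units at the primes not over $p$. Hence a positive power of $u$, divided by a suitable product of integral powers of $g(\chi)$'s, is an algebraic unit. All the conjugates of this unit have absolute value $1$. By Kronecker's Theorem it is a root of unity, and the lemma follows.
\end{proof}

We can now state and prove our main result.

\begin{theorem}\label{main}
Let $n\ge2$ be an integer.
\begin{enumerate}
\item There is a symmetric association scheme with an eigenvalue of degree $n$ over $\Qab$. In particular, the cyclotomic eigenvalue conjecture is false.
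\item There is an association scheme with an irreducible character whose Schur index is divisible by $n$, and whose field of values is an abelian number field containing no roots of unity other than $\pm1$.
\item Let $M\subset\C$ be a finite Galois extension of $\Q$ with metabelian Galois group. Then $M$ is contained in the field of values of an irreducible character of an association scheme if and only if complex conjugation is central in $\Gal(M/\Q)$. In that case the character can be chosen linear.
\end{enumerate}
\end{theorem}

\begin{proof}
We start with a remark that is used in (1) and (3). Apply Proposition~\ref{realize} with $N=2n$ and $t=1$, and write $z=z_\lambda$. If $y^n=z^{-1}$, then $\theta=q^{k/2}zy$ satisfies
\begin{equation}\label{theta}
\theta^N=\gamma,\qquad\theta\overline\theta=q^k,\qquad\text{and}\qquad\Qab(\theta)=\Qab(y).
\end{equation}

(1). Let $N=2n$. Choose a prime $m\ge N+2$, so that $m\ge7$, and a prime $q=p$ with $p\equiv1\bmod m$. Choose $\log$ and $\lambda$ so that $\chi=\omega^{-(p-1)/m}$. Let $f$ be given by Proposition~\ref{realize}(1), and let $H$ be generated by $(1,1,1)$. By Proposition~\ref{data}(2), the scheme $\X(f,H)$ is commutative and the number $\theta$ in (\ref{theta}) is an eigenvalue of $T$.

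Here $z=J(\chi,\chi^3)/J(\chi^2,\chi^2)\in\Q(\zeta_m)$. If $\tau_j(\zeta_m)=\zeta_m^j$, then (\ref{stick}) gives
$$v_p(\tau_j(z))=\fr{\frac jm}+\fr{\frac{3j}m}-2\fr{\frac{2j}m}.$$
This equals $0$ for $j=1$, and it equals $-1$ for $m/3<j<m/2$. Such a $j$ exists because $m\ge7$. Every prime $\ell$ dividing $n$ satisfies $\ell<m<p$, so Lemma~\ref{kummer} shows that $z$ is not an $\ell$-th power in $\Qab$. By Kummer theory, $\Qab(\theta)/\Qab$ is cyclic of degree $n$, and the conjugates of $\theta$ over $\Qab$ are the $\zeta\theta$ with $\zeta^n=1$.

The symmetrization has the eigenvalue $\theta+q^k/\theta$. If this were equal to $\zeta\theta+q^k/(\zeta\theta)$ for some $\zeta\ne1$, then $\theta^2=q^k/\zeta$, and $\theta$ would lie in $\Qab$. So the eigenvalue has $n$ distinct conjugates over $\Qab$.

(2). Let $N=4n$, $q=2^N$ and $m=q-1$, and choose $\log$ and $\lambda$ so that $\chi=\omega^{-1}$. Let $f$ and $\pi$ be given by Proposition~\ref{realize}(2) with $x=y=1$. By (\ref{gauss}), the triple $(1,2,\pi)$ is admissible and $z_\lambda=q/G(\chi)^2$. Since $2$ has order $N$ modulo $m$, Proposition~\ref{data}(3) gives a scheme with a simple component $(E/F,\sigma,\gamma)$. The roots of unity of $E$ are the $\pm\zeta_m^j$, and only $\pm1$ are fixed by $\sigma$.

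The prime $2$ is unramified in $E$, with decomposition group $\langle\sigma\rangle$. So at the prime defined by $v_2$, the extension $E/F$ is unramified of local degree $N$. The local index of the cyclic algebra at this prime is then the order of $v_2(\gamma)$ in $\Z_N$ (see \cite[\S31]{Rei}). By (\ref{stick}) we have $v_2(G(\chi))=1$, and hence
$$v_2(\gamma)=\frac{N^2k}{2}+(N-2)^2\equiv4\mod N.$$
Thus the local index is $n$, and $n$ divides the Schur index.

(3). Let $\rho$ be an irreducible character of a scheme and let $\tau$ be an automorphism of $\C$. The conjugate of $\rho$ by $\tau$ is again an irreducible character. Every irreducible character takes complex conjugate values on an adjacency matrix and its transpose. Hence $\tau$ commutes with complex conjugation on the field of values of $\rho$. This proves that the condition is necessary.

For the converse, let $\Omega$ be the union of the fields of values of all linear characters of all schemes. The tensor product of two linear characters is a linear character of the direct product of the schemes, and its field of values is the compositum of the two fields. So $\Omega$ is a field, and it suffices to show that $M\subseteq\Omega$. The schemes of cyclic groups show that $\Qab\subseteq\Omega$.

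Let $V$ be the group of the nonzero elements of $\Qab$ all of whose roots, of all orders, lie in $\Omega$. An element of $\Qab$ belongs to $V$ as soon as some positive power of it does. Let $\chi$ be a character of order $m\ge2$ of some $\F_q^\times$, with $\chi(-1)=1$. Write $\chi=\lambda\circ\log$ with $\lambda$ faithful. Propositions~\ref{realize}(2) and \ref{data}(1), together with (\ref{theta}) for all values of $n$, show that $g(\chi)g(\chi^j)/g(\chi^{j+1})\in V$ for every $j$. The product of these numbers for $1\le j<m$ is $g(\chi)^m$, so $g(\chi)\in V$. By Lemma~\ref{span},
\begin{equation}\label{circle}
u\in V\quad\text{for every }u\in\Qab\text{ with }u\overline u=1.
\end{equation}

Next we show that $\sqrt b\in\Omega$ for every totally positive $b\in\Qab$. The quaternion algebra $(-1,b)$ over $\Q(b)$ splits at the real primes and at almost all finite primes. The layers of the cyclotomic $2$-power tower of $\Q(b)$, obtained by adjoining $\zeta_{2^j}+\zeta_{2^j}^{-1}$, are totally real. At each finite prime their local degrees are unbounded powers of $2$. So one of these layers splits the algebra, by the Albert-Brauer-Hasse-Noether Theorem \cite[\S32]{Rei}. In that layer $b$ is a sum of two squares. Thus $b=c\overline c$ for some $c\in\Qab$, and $\sqrt b=\pm c\,(\overline c/c)^{1/2}$ lies in $\Omega$ by (\ref{circle}).

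Finally, assume that complex conjugation is central in $\Gal(M/\Q)$. Then it is central in $\Gal(M\Qab/\Q)$. Since $\Gal(M/\Q)$ is metabelian, $M\Qab/\Qab$ is abelian. So it is generated by nonzero elements $y$ having a positive power in $\Qab$. For such a $y$, an element of $\Gal(M\Qab/\Qab)$ multiplies $y$ by a root of unity and $\overline y$ by its inverse. Hence $b=y\overline y$ belongs to $\Qab$, and it is totally positive because complex conjugation is central. On the other hand, a positive power of $y/\overline y$ lies in $\Qab$ and has absolute value $1$. By (\ref{circle}), the square roots of $y/\overline y$ lie in $\Omega$. As $y^2=b\cdot(y/\overline y)$, we conclude that $y\in\Omega$. Therefore $M\subseteq\Omega$.
\end{proof}

\end{document}
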